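\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Quantization in arbitrary dimension]{Quantization for an elliptic equation with Trudinger--Moser growth on compact manifolds of arbitrary dimension}
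\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonnegative solutions of bounded energy to $-\Delta u+\tau u=f(x,u)$, where $f$ grows like $e^{u^2}$, on a closed manifold of dimension $n\ge3$. We prove that the energy lost in a weak limit is carried by a closed $(n-2)$-rectifiable set, and that its density is an integer multiple of $4\pi$. When the weak limit is bounded, the lost energy defines a stationary integral varifold. The case $n=2$ is the quantization theorem of Druet and Yang.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $(M,g)$ be a compact Riemannian manifold without boundary, of dimension $n\ge3$. Put $m=n-2$ and $\Delta=\dv\n$. We consider functions $f_k\in C^1(M\times[0,\infty))$ with the following properties:
\begin{enumerate}
\item[(H1)] $f_k(x,t)>0$ for $t>0$, and $f_k\to f_\infty$ in $C^1_{\rm loc}(M\times[0,\infty))$;
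\item[(H2)] $\p_tf_k(x,t)/(tf_k(x,t))\to2$ as $t\to\infty$, uniformly in $k$ and $x$;
\item[(H3)] $|\n_xf_k|\le C(1+f_k)$.
\end{enumerate}
The model is $f_k=\lambda_kte^{t^2}$ with $0<\lambda_k\to\lambda_\infty\ge0$. Let $\tau_k$ be positive continuous functions converging uniformly to $\tau_\infty>0$, and let $u_k\in C^2(M)$ solve
\begin{equation}\label{eq}
-\Delta u_k+\tau_ku_k=f_k(x,u_k),\qquad u_k\ge0.
\end{equation}
With $F_k(x,t)=\int_0^tf_k(x,t')\,dt'$, the associated energy is
\[
J_k(u)=\frac12\int_M(|\n u|^2+\tau_ku^2)\,dv-\int_MF_k(x,u)\,dv ,
\]
and $J_\infty$ is defined in the same way. Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)} and $J_k(u_k)\to\beta\in\R$. After passing to a subsequence, there are a nonnegative weak solution $u_\infty\in W^{1,2}(M)$ of the limit equation, a closed $(n-2)$-rectifiable set $S$ with $\cH^{n-2}(S)<\infty$, and a measurable function $N:S\to\{1,2,3,\dots\}$ such that:
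\begin{enumerate}
\item[(i)] $u_k\to u_\infty$ weakly in $W^{1,2}(M)$ and strongly in $C^1_{\rm loc}(M\setminus S)$.
\item[(ii)] In the sense of measures,
\[
|\n u_k|^2dv\wk|\n u_\infty|^2dv+4\pi N\,\cH^{n-2}\llcorner S .
\]
In particular $\beta=J_\infty(u_\infty)+2\pi\int_SN\,d\cH^{n-2}$.
\item[(iii)] If $u_\infty$ is bounded, the integral varifold $(S,N)$ is stationary.
\end{enumerate}
\end{theorem}

For unbounded $u_\infty$ we obtain only the balance law \eqref{balance} in place of (iii). For the model equation we have the following consequence.

\begin{corollary}\label{model}
Let $f_k=\lambda_kte^{t^2}$ with $\lambda_k\to0$, and let $u_k>0$ solve \eqref{eq} with $J_k(u_k)\to\beta$. Then $u_\infty=0$, and $\beta/2\pi$ is the mass of a nonzero stationary integral $(n-2)$-varifold in $M$. If $n=3$, this varifold is a geodesic net, and $\beta=2\pi\sum_iN_i\ell_i$, where $\ell_i$ and $N_i$ are the lengths and multiplicities of its edges.
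\end{corollary}

When $n=2$, the set $S$ is finite and (ii) reads $\beta=J_\infty(u_\infty)+2\pi N$. After the work of Adimurthi and Struwe \cite{AS} at low energy, this was proved by Druet \cite{D} for planar domains and by Yang \cite{Y} for closed surfaces. Our hypotheses are a subset of those of \cite{Y}. For the model nonlinearity, the two-dimensional result was sharpened by Druet and Thizy \cite{DT} and by De Marchis, Malchiodi, Martinazzi and Thizy \cite{DMMT}. Analogues of higher order are due to Struwe \cite{S} and to Martinazzi and Struwe \cite{MS}. All these papers work in the critical dimension of the operator, where concentration occurs at points.

Concentration in codimension two does occur for $n\ge3$. Any blowing-up sequence on a surface lifts through a Riemannian submersion with minimal fibres, such as a product or the Hopf fibration. We know of no earlier description of general blowing-up sequences for \eqref{eq} with $n\ge3$. The closest results concern other equations. For harmonic maps, the defect measure is rectifiable by Lin \cite{L} and quantized by Lin and Rivi\`ere \cite{LR} and by Naber and Valtorta \cite{NV}. Integral varifolds arise from the Allen--Cahn equation \cite{HT} and from the abelian Higgs equations \cite{PS1}. For the Liouville equation in higher dimensions, see \cite{DH,FWWW}. Integrality is not automatic in such problems: Pigati and Stern \cite{PS2} showed that for the Ginzburg--Landau equation it holds when $n=2$ and fails for every $n\ge3$.

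For $n\ge3$ there is no Trudinger--Moser inequality in $W^{1,2}$, and the potential $F_k$ enters the monotonicity formula with the wrong sign. We also have no classification of bubbles at our disposal. The proof uses instead the geometry of one parabola. Let $U(s)$ be the mean of $u$ on a sphere of radius $e^{-s}$. A two-dimensional bubble of height $\ga$ corresponds to the chord $U=2s/\ga$ of the parabola $U^2=2s$, and the energy of this chord is $2\pi\int U'^2ds=4\pi$. We first prove an $\e$-regularity theorem that holds everywhere below the parabola. Next we show that, on typical slices transversal to $S$, the slope of $U$ is at most $2/\ga$, where $\ga$ is the lowest level of $u$ that carries energy. A path that reaches the parabola must therefore follow the chord. Finally, the equality case and a Littlewood--Paley estimate show that almost every slice loses exactly $4\pi$ at the level $\ga$, and we conclude by induction.

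The study of spherical means on a logarithmic scale comes from \cite{D,S}. The use of good slices follows \cite{A,L,LR}. The idea of deriving a Pohozaev inequality by comparing the drop of the energy density with the monotonicity formula appears in \cite{PS2}.

Section 2 contains the weak convergence and the local identities. Section 3 proves $\e$-regularity and rectifiability. The estimate of the slope is in Section 4, quantization is proved in Section 5, and Section 6 concludes.

We pass to subsequences freely and often drop the index $k$, writing $f$ and $F$ for $f_k(x,u_k)$ and $F_k(x,u_k)$. We call $\int_Auf\,dv$ the \emph{mass} of a set $A$.

\section{Weak convergence and local estimates}

Integrating (H2) and (H3), we find for every $\delta>0$ a constant $C_\delta$ such that
\begin{equation}\label{growth}
(1+t)f_k+F_k\le C_\delta e^{(1+\delta)t^2},\qquad F_k\le(1+\delta)\frac{f_k}{2t}+C_\delta,\qquad|\n_xF_k|\le C(t+F_k).
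\end{equation}
Multiplying \eqref{eq} by $X\cdot\n u$, for a smooth vector field $X$, gives
\begin{equation}\label{stress}
\int_M\Big(\big(\tfrac12|\n u|^2-F\big)\dv X-\n X(\n u,\n u)-\tau u\,X\cdot\n u-X\cdot\n_xF\Big)dv=0 .
\end{equation}

\begin{lemma}\label{weak}
Up to a subsequence, $u_k\wk u_\infty$ in $W^{1,2}$, and $f,F,\n_xF$ converge in $L^1$ to the corresponding functions of $u_\infty$. The limit is a weak solution with $u_\infty f_\infty(x,u_\infty)\in L^1$. Moreover
\[
du_k\otimes du_k\,dv\wk du_\infty\otimes du_\infty\,dv+A\mu,
\]
where $\mu\ge0$ is a measure, $A\ge0$ and $\operatorname{tr}A=1$. Finally $\beta=J_\infty(u_\infty)+\frac12\mu(M)$.
\end{lemma}

\begin{proof}
We have $\int(|\n u|^2+\tau u^2)=\int uf$ and $F\le\frac14uf+C$. So both integrals are bounded. By \eqref{growth}, the functions $f,F,\n_xF$ are then equi-integrable. The assertions follow from the theorems of Rellich, Vitali and Fatou, with $A\mu$ the limit of $d(u_k-u_\infty)\otimes d(u_k-u_\infty)\,dv$.
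\end{proof}

Throughout, $r=e^{-s}$ is a small radius and we call $s$ the \emph{time}. Set
\[
\av\phi(x,s)=\frac1{|\mathbb S^{n-1}|r^m}\int_{B_r(x)}\phi\,dv,\qquad E=\av{|\n u|^2},\quad\theta=\av f,\quad\Psi=\av F,
\]
and $E^+(x,s)=E(x,s-1)$. Recall that $|\mathbb S^{n-1}|$ is $2\pi$ times the volume of the unit ball of $\R^m$. Let $U(x,s)$ and $R(x,s)$ be the means of $u$ and of $(r\p_ru)^2$ on $\p B_r(x)$, taken with respect to the round measure in normal coordinates. By the trace and Poincar\'e inequalities,
\begin{gather}
|U(x',s')-U(x,s)|\le C_KE^+(x,s)^{1/2}\quad\text{if }d(x,x')\le r,\ s\le s'\le s+K,\label{osc}\\
\int_{B_r(x)}|u-U(\cdot,s')|^2dv\le Ce^{-2s'}\int_{B_{2r}(x)}|\n u|^2dv\quad\text{if }s'\ge s.\label{poinc}
\end{gather}
Thus $U$ changes by $O(1)$ between nearby balls of comparable radii on which $E$ is bounded. We also note that if $w,\phi\ge0$ and $-\Delta w\le\phi$, then the Riemannian spherical means of $w$ satisfy
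\begin{equation}\label{sub}
\p_s\bar w\le C\av\phi+Cr\bar w .
\end{equation}

\begin{lemma}
We have $|\p_sU|^2\le R$ and
\begin{gather}
\p_sU=\theta+O\big(r^2(U+E^{1/2}+R^{1/2})\big),\label{flux}\\
\p_s(E-2\Psi)=-2R+4\Psi+O\big(r(1+U^2+E+\Psi+R)\big),\label{mono}\\
\theta^2+\av{(u-U(x,s))_+f}\le C(E^++r^2U^2).\label{cacc}
\end{gather}
\end{lemma}

\begin{proof}
The first inequality is Jensen's, and \eqref{flux} is the divergence theorem. For \eqref{mono}, use \eqref{stress} with $X=d_x\n d_x$ restricted to $B_r(x)$, where $d_x=d(x,\cdot)$ and $\n X=\mathrm{Id}+O(r^2)$. For \eqref{cacc}, test \eqref{eq} with $\chi$ and with $\chi^2(u-U(x,s))_+$, where $\chi$ is a cut-off function between $B_r(x)$ and $B_{2r}(x)$.
\end{proof}

Since $\int_s^{s+1}R\le CE(x,s)$, the error terms in \eqref{flux} and \eqref{mono} have integral $O(e^{-s_1/2})$ over any interval $[s_1,s_2]$ on which $E$, $\Psi$ and $U^2/s$ are bounded.

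Let $0<\ka\le1$. We say that $(x,s)$ is \emph{$\ka$-subcritical} if $U(x,s)^2\le(2-\ka)s$. Given a starting time $s_0$, put
\[
T_\ka(x)=\inf\{s\ge s_0:U(x,s)^2\ge(2-\ka)s\}\in[s_0,\infty].
\]
We say that $x$ is \emph{$\ka$-idle} if $u(x)^2\le(2-\ka/2)T_\ka(x)$.

\begin{lemma}\label{idle}
There is $c=c(\ka)>0$ such that the following hold for large $s$.
\begin{enumerate}
\item[(i)] If $I$ is the set of $\ka$-idle points for the starting time $s$, then
\[
\av{((1+u)f+F)\1_I}(x,s)\le C_\ka e^{-cs}(1+E^+).
\]
\item[(ii)] If $(x,s)$ is $\ka$-subcritical, then $\av{uf}+s^{1/2}\theta+s\Psi\le C_\ka(E^++e^{-cs})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{growth}, the set $\{u^2\le(2-\ka/2)s\}$ contributes at most $C_\ka e^{-cs}$ to each quantity. On its complement, in case (ii), we have $\sqrt s\le u\le C_\ka(u-U(x,s))$. So (ii) follows from \eqref{cacc} and \eqref{growth}.

For (i), let $I_j$, $j\ge0$, be the set of idle points of $B_r(x)$ where $s+j<u^2/(2-\ka/2)\le s+j+1$. On $I_j$ we have $s+j<T_\ka$, hence $u-U(\cdot,s+j)\ge c$. By \eqref{poinc}, $|I_j|\le C_\ka e^{-2(s+j)}r^mE^+$. On the other hand $(1+u)f+F\le C_\ka e^{(2-\ka/4)(s+j)}$ on $I_j$. Now sum over $j$.
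\end{proof}

\section{Concentration analysis}

\subsection{Regularity below the parabola}

\begin{proposition}\label{eps}
For $0<\ka\le1$ there is $\e_\ka>0$ with the following property. Suppose that $s_0$ is large, depending on $\ka$, that $(x_0,s_0)$ is $\ka$-subcritical, and that $E(x_0,s_0)\le\e_\ka$. Then on $B_{r_0/8}(x_0)$, where $r_0=e^{-s_0}$,
\[
u\le U(x_0,s_0)+1,\qquad r_0^2(f+u)\le e^{-cs_0},\qquad|\n u|\le C\fint_{B_{r_0}(x_0)}|\n u|+\frac{e^{-cs_0}}{r_0}.
\]
\end{proposition}

\begin{proof}
Constants in this proof depend on $\ka$. Write $U_0=U(x_0,s_0)$ and $\e=\e_\ka$, and take $s_0$ so large that $e^{-cs_0}\le\e$. Let $T=T_{\ka/2}$, with starting time $s_1=s_0+3$. Let $B^j$ be the ball with centre $x_0$ and radius $(\frac14+2^{-j-2})r_0$.

\emph{Step 1. We have $T\ge2^js_0$ on $B^j$ for all $j\ge0$.}
This is clear for $j=0$. Assume it up to $j$, and take $x\in B^{j+1}$ and $s_1\le s\le\min\{T(x),2^{j+1}s_0\}$. Put
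\[
i=\min\{j,\lfloor s-s_1\rfloor\},\qquad t(s)=\max\{s,2^is_0\}.
\]
Then $B_r(x)\subset B^i$. Hence the points of $B_r(x)$ where $u^2\le(2-\ka/4)t(s)$ are $\frac\ka2$-idle for the starting time $s$. At the other points $u\le C(u-U(x,s))$, so that $F\le C(u-U(x,s))f/t(s)+C$. Lemma \ref{idle}(i) and \eqref{cacc} give
\[
\Psi(x,s)\le C\big(t(s)^{-1}+e^{-cs}\big)E^+(x,s)+Ce^{-cs}.
\]
The integral of $1/t(s)$ over $[s_1,2^{j+1}s_0]$ is bounded independently of $j$. We apply Gronwall's lemma in \eqref{mono} to the running supremum of $E$, and obtain $E(x,s)+\int_{s_1}^sR\le C\e$. Since $|\p_sU|^2\le R$, it follows that
\begin{equation}\label{gauss}
U(x,s)\le U_0+C\sqrt{\e(s-s_0)}.
\end{equation}
For small $\e$ the right-hand side is less than $\sqrt{(2-\ka/2)s}$. Therefore $T(x)\ge2^{j+1}s_0$.

\emph{Step 2. Conclusion.}
Now \eqref{gauss} holds on $B_{r_0/4}(x_0)$ for all $s\ge s_1$. By \eqref{poinc},
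\[
\big|B_{r_0/4}(x_0)\cap\{u>U_0+1+C\sqrt{\e t}\}\big|\le Ce^{-2t}r_0^n\qquad(t\ge3).
\]
So $\exp(c(u-U_0)_+^2/\e)$ has bounded mean on this ball. We use $u^2\le(1+\delta)U_0^2+C_\delta(u-U_0)_+^2$ in \eqref{growth}, and fix first $\delta$ and then $\e$ small. The mean $L^{2n}$ norm of $r_0^2(f+u)$ is then at most $Ce^{-\ka s_0/2}$. Elliptic estimates give the gradient bound, and the other two bounds follow from it.
\end{proof}

\subsection{The concentration set}

We use \cite[Theorem 1.3]{ADHR} in the following form. Let $\mathsf T$ be a matrix-valued measure on an open subset of $\R^n$ whose divergence is a measure. Then, on every Borel set of zero $m$-dimensional integral-geometric measure, the polar of $\mathsf T$ has rank less than $m$, $|\mathsf T|$-almost everywhere.

\begin{proposition}\label{rect}
There is a closed $m$-rectifiable set $S$ with $\cH^m(S)<\infty$ such that $u_k\to u_\infty$ in $C^1_{\rm loc}(M\setminus S)$ and $\mu=\Theta\cH^m\llcorner S$ with $\Theta>0$. At $\cH^m$-almost every $p\in S$, the tensor $2A(p)$ is the projection onto $(T_pS)^\perp$, and
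\begin{equation}\label{typ}
\av{|\n u_\infty|^2}(p,s)\to0,\qquad U_\infty(p,s)^2=o(s)\qquad(s\to\infty).
\end{equation}
\end{proposition}

\begin{proof}
Let $M\setminus S$ be the open set of points $p$ such that, for some $s$ large enough for Proposition \ref{eps} with $\ka=1$,
\[
U_\infty(p,s)^2<s,\qquad(\mu+|\n u_\infty|^2dv)(\overline{B_r(p)})<\e_1|\mathbb S^{n-1}|r^m .
\]
Proposition \ref{eps} gives $C^1$ convergence near such points, so $\mu$ is carried by $S$.

Outside an $\cH^m$-null set, $\av{|\n u_\infty|^2+u_\infty f_\infty}\to0$ as $s\to\infty$. Testing the limit equation with truncations of $u_\infty$ shows that $-\Delta u_\infty^2\le2u_\infty f_\infty$. So \eqref{sub} yields \eqref{typ} at these points. At those among them that lie in $S$, the lower $m$-density of $\mu$ is at least $2\pi\e_1$. Hence $\cH^m\llcorner S\le C\mu$.

In the limit, \eqref{stress} shows that the sum of $(\frac12\mathrm{Id}-A)\mu$ and an $L^1$ tensor has divergence in $L^1$. Since $A\ge0$ has trace one, $\frac12\mathrm{Id}-A$ has rank at least $m$. By the theorem quoted above, applied in charts, $\mu$ vanishes on sets of zero integral-geometric measure. Thus $\mu\ll\cH^m$. By the Besicovitch--Federer theorem \cite[Chapter 18]{M}, the purely unrectifiable part of $S$ is $\mu$-null, and hence $\cH^m$-null.

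Blowing up at almost every $p\in S$, we see that $(\frac12\mathrm{Id}-A(p))\cH^m\llcorner T_pS$ is divergence free. So $A(p)=\frac12\mathrm{Id}$ on $(T_pS)^\perp$. This exhausts the trace, and $A(p)$ vanishes on $T_pS$.
\end{proof}

\subsection{Sheets}

From now on $(u_k)$ denotes any sequence of members of the given family, with repetitions allowed. Given radii $r_k=e^{-s_k}\to0$ and normal coordinates $x=(y,z)\in\R^2\times\R^m$ centred at points $p_k$, we put
\[
\hat u(x)=u_k(r_kx),\qquad\hat f(x)=r_k^2f_k(r_kx,\hat u(x)),\qquad P=\{y=0\}.
\]
We call these data a \emph{sheet} of \emph{density} $\Theta>0$ and \emph{height} $h<2$ if, locally in $\R^n$,
\[
|\n\hat u|^2dx\wk\Theta\cH^m\llcorner P,\qquad\n_z\hat u\to0\ \text{ in }L^2,\qquad U(p_k,s_k)^2/s_k\to h.
\]
If these conditions hold only near the origin, we obtain a sheet by multiplying $r_k$ by a factor that tends to zero slowly enough. We call this \emph{shrinking}. Also, from a sequence of sheets with $(\Theta_i,h_i)\to(\Theta,h)$, where $\Theta>0$ and $h<2$, a diagonal argument produces a sheet of density $\Theta$ and height $h$.

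\begin{lemma}\label{planes}
Suppose that $U(p_k,s_k)^2/s_k\to h\le2-\ka$, that $\n_z\hat u\to0$ in $L^2_{\rm loc}$, and that $\limsup\int_{B_K}|\n\hat u|^2\le CK^m$ for all $K\ge1$. Then, up to a subsequence, there are finitely many planes $P_j$ parallel to $P$, possibly none, and numbers $\Theta_j\ge2\pi\e_{\ka/2}$, such that $\hat u-U(p_k,s_k)\to0$ in $C^1_{\rm loc}$ away from the planes and
\[
\n\hat u\otimes\n\hat u\,dx\wk\tfrac12\mathrm{Id}_{\R^2}\,\hat\mu,\qquad\hat\mu=\sum_j\Theta_j\cH^m\llcorner P_j .
\]
Every limit of $\hat u\hat f\,dx$ lies between $\hat\mu$ and $(1-\sqrt{h/2})^{-1}\hat\mu$.
\end{lemma}

\begin{proof}
Write $U=U(p_k,s_k)$. By \eqref{osc}, all nearby balls of comparable radius are $\frac\ka2$-subcritical, so $\theta,\Psi\to0$ on them. The weak limit of $\hat u-U$ is therefore harmonic. It is independent of $z$ and has finite Dirichlet integral in $y$, so it vanishes.

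Using \eqref{stress} with fields in the $z$-directions, we see that the limit $\hat\mu$ of $|\n\hat u|^2dx$ is the product of $dz$ and a finite measure $\mu'$ on $\R^2$. By Proposition \ref{eps}, $\hat u-U\to0$ in $C^1$ near every point with $\mu'(\{y\})<2\pi\e_{\ka/2}$. This gives the planes. The form of the tensor follows from \eqref{stress} with fields that are affine in $y$ near $P_j$.

Testing the equation with $\hat u-U$ times a cut-off function gives $(\hat u-U)\hat f\,dx\wk\hat\mu$. For each $\delta>0$ the levels $u^2\le(2-\delta)s_k$ contribute nothing to the limit, by \eqref{growth}. The last assertion follows.
\end{proof}

After recentring and shrinking, each plane $P_j$ gives a sheet of density $\Theta_j$ and height $h$.

\section{Neck estimate}

In this section we fix a sheet of density $\Theta$ and height $h<1$, and $s_k$ is the starting time. We use the unscaled coordinates $(y,z)$, in which $g$ is Euclidean up to $O(r_k^2)$. Let
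\[
D=\{|y|\le r_k\},\qquad Q=[-r_k,r_k]^m,\qquad[\phi](z)=\int_{|y|<2r_k}\phi(y,z)\,dy .
\]
Let $\mathcal M$ be the Hardy--Littlewood maximal function in $z$ over radii at most $r_k$. A property holds for \emph{most} $z$ if it fails only on a subset of $Q$ of measure $o(r_k^m)$. A mass is \emph{negligible} if it is $o(r_k^m)$. Constants may depend on an upper bound for $\Theta$. A constant $C$ without subscript does not depend on the small parameters $\ka,\eta,\sigma$.

\subsection{Good slices}

We recall Allard's strong constancy lemma \cite{A}; see also \cite[Lemma 2.1]{ADHR}. Suppose $e_j\ge0$ and $\n e_j=\dv a_j+b_j$, where $e_j,b_j$ are bounded in $L^1$ and $a_j\to0$ in $L^1$. Then $(e_j)$ is precompact in $L^1_{\rm loc}$. Arguing by contradiction, we deduce the following. If $e\ge0$ and $\n e=\dv a+b$ on the double of a cube $q\subset\R^m$ of side $\rho$, then for every $\e>0$
\begin{equation}\label{allard}
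\int_q\Big|e-\fint_qe\Big|\le\e\int_{2q}e+C_\e\int_{2q}(|a|+\rho|b|).
\end{equation}

Fix a cut-off function $\chi$ on $\R^2$ equal to $1$ on $\{|y|\le2\}$. For $\rho\le r_k$ and $p\in\rho\mathbb Z^2$ with $|p|\le2r_k$, put
\[
e_p(z)=\int\chi\Big(\frac{y-p}\rho\Big)|\n u|^2dy,\qquad\omega(z,\rho)=\sum_p\Big|e_p(z)-\fint_{q(z)}e_p\Big|,
\]
where $q(z)$ is the cube of the grid $\rho\mathbb Z^m$ that contains $z$.

\begin{lemma}\label{const}
We have $\fint_Q\omega(z,\rho)\,dz\to0$ uniformly in $\rho\le r_k$, and $\fint_{2Q}|[|\n u|^2]-\Theta|\,dz\to0$.
\end{lemma}

\begin{proof}
Use \eqref{stress} with $X=\chi((y-p)/\rho)\zeta(z)\p_{z_\alpha}$. It gives $\n e_p=\dv a+b$, where $|a|+\rho|b|$ is bounded by the integral in $y$, over the support of the cut-off function, of
\[
C\big(|\n u||\n_zu|+F+r_k(|\n u|^2+u^2+1)\big).
\]
The integral of this function over any ball of radius $O(r_k)$ is $o(r_k^m)$. Summing \eqref{allard} over $p$ and $q$ proves the first claim. The second follows from the same argument at the scale $r_k$, since $\n\hat u\to0$ locally uniformly away from $P$.
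\end{proof}

By the maximal inequality, there is a closed set $G\subset Q$, containing most $z$, on which
\begin{equation}\label{good}
\mathcal M\big(|[|\n u|^2]-\Theta|+[|\n_zu|^2+u^2]\big)=o(1)
\end{equation}
uniformly. Let $z_k\in G$, $s\ge s_k$ and $\rho=e^{-s}$. We call $\{y\in D,\ |z-z_k|=O(\rho)\}$ the \emph{slab} at $(z_k,s)$. On it $E^+(\cdot,s)$ is bounded. For each $\e>0$, its points with $E(\cdot,s)>\e$ project into $O(1/\e)$ discs of radius $\rho$ in the $y$-plane.

If all points of $D\times\{z_k\}$ are $\ka$-subcritical at time $s$, we can apply Lemma \ref{planes} at the scale $\rho$ around each of these discs. We obtain finitely many \emph{planes of the slab}. Their total density is at most $\Theta$, and every point of the slab where $E$ stays bounded away from zero is within $O(\rho)$ of one of them.

Let $G'\subset G$ be a closed set containing most $z$, and put $d(z)=\dist(z,G')$. We call $x=(y,z)\in D\times Q$ a \emph{$\ka$-carrier} for $G'$ if it is not $\ka$-idle and $d(z)\le e^{-T_\ka(x)}$. Proposition \ref{eps} shows that
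\begin{equation}\label{F}
E(x,s)>\e_\ka\quad\text{if $x$ is not $\ka$-idle and }s_k\le s\le T_\ka(x).
\end{equation}
Here $\e_\ka$ can be replaced by $\e_1$ if $(x,s)$ is $1$-subcritical.

\begin{lemma}\label{whit}
We have
\[
\int_{D\times(Q\setminus G')}\big(u(x)-U(x,-\log d(z))\big)_+f\,dv=o(r_k^m).
\]
The points of $D\times Q$ that are not $\ka$-carriers have negligible mass.
\end{lemma}

\begin{proof}
Cover $Q\setminus G'$ by balls of radii $d(z_i)/10$, centred at points $z_i$, whose fifths are disjoint. For each $i$, cover $D$ by discs of the same radius with bounded overlap. On each product apply \eqref{cacc} and \eqref{osc}. By \eqref{good} at a point of $G'$ nearest to $z_i$, the sum over the discs is at most $Cd(z_i)^m$. The sum over $i$ is then at most $C|Q\setminus G'|$.

The idle points have negligible mass by Lemma \ref{idle}(i). If $x$ is not idle and $d(z)>e^{-T_\ka(x)}$, then $u(x)\le C_\ka(u(x)-U(x,-\log d(z)))$, and the first assertion applies.
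\end{proof}

\subsection{The slope of the spherical means}

We say that the sheet has \emph{bottom level} $\ga=\ga_k$ if $\sqrt{s_k}\le\ga\le s_k$ and, for all $\e>0$ and $K\ge1$,
\begin{gather}
\int_{\{|x|<Kr_k,\ u\le(1-\e)\ga\}}(\ga f+\ga^2F)\,dv=o(r_k^m),\label{b1}\\
\liminf r_k^{-m}\int_{(D\times Q)\cap\{u\le(1+\e)\ga\}}uf\,dv>0.\label{b2}
\end{gather}
Since $s_k\ge\ga$, errors of size $e^{-cs_k}$ are smaller than any power of $1/\ga$. Put $L=\ga^2/2$ and
\[
V=U/\ga,\qquad\vartheta=\tfrac12\ga\theta,\qquad\psi=\ga^2\Psi .
\]
In the variable $\sigma=s/L$, the parabola is $V^2=\sigma$ and the chord is $V=\sigma$. We measure the deviation from the chord by
\[
\cR(x,s)=\fint_{\p B_r(x)}\big(\tfrac12\ga r\p_ru+1\big)^2+|\vartheta-\psi|,\qquad\cR^*(x,s)=\min\Big\{1,\int_{s-2}^s\cR(x,s')\,ds'\Big\}.
\]

\begin{proposition}\label{neck}
Suppose that the sheet has bottom level $\ga$. There is a closed set $G'\subset G$, containing most $z$, with the following properties. Let $0<\ka\le1$, $x_k\in D\times G'$ and $s_k\le t_k'\le t_k\le\min\{T_\ka(x_k),4L\}$. Then for $s_k\le s\le t_k$ and $\rho=e^{-s}$,
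\begin{equation}\label{grad}
\vartheta(x_k,s)\le C_\ka,\qquad\fint_{B_\rho(x_k)}|\n u|\le\frac{C_\ka}{\ga\rho}+\frac{o(1)}{r_k}.
\end{equation}
Moreover
\begin{equation}\label{slope}
V(x_k,t_k)-V(x_k,t_k')+\frac1{2L}\int_{t_k'}^{t_k}\cR^*(x_k,s)\,ds\le\frac{t_k-t_k'}L+o(1).
\end{equation}
\end{proposition}

As the sequences are arbitrary, the terms $o(1)$ are uniform for fixed $\ka$.

\begin{proof}
\emph{Step 1. Choice of $G'$.}
Let $\delta_k\to0$ and $K_k\to\infty$ slowly. For $\rho=e^{-s}$ put
\[
\mathcal N(z,s)=\rho^{-m}\int_{|\zeta-z|<K_k\rho}\big[|\n_zu|^2\1_{\{1/K_k\le\ga\rho|\n_zu|\le K_k\}}\big](\zeta)\,d\zeta .
\]
The indicator function is nonzero at a given point only for an interval of times of length $2\log K_k$. So by Fubini's theorem, the mean over $Q$ of $\int_{s_k+\log K_k}^{4L}\mathcal N\,ds$ is at most $CK_k^m\log K_k\fint_{2Q}[|\n_zu|^2]$, which tends to zero. Using also \eqref{b1} and Lemma \ref{const}, we choose $G'$ so that on it
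\begin{gather}
\mathcal M\big[(\ga f+\ga^2F)\1_{\{u\le(1-\delta_k)\ga\}}\big]\le\delta_k,\label{g1}\\
\frac1L\int_{s_k+\log K_k}^{4L}\big(\omega(z,e^{-s})+\ga^2\mathcal N(z,s)\big)ds\le\delta_k.\label{g2}
\end{gather}

\emph{Step 2. Proof of \eqref{grad}.}
Lemma \ref{idle}(ii) gives $\av{uf}\le C_\ka$. With \eqref{g1} this bounds $\vartheta$. By \eqref{growth} and \eqref{g1} we also have
\begin{equation}\label{psi}
\vartheta-\psi\ge\tfrac12\ga\av{(1-\ga/u)_+f}-o(1)\ge-o(1).
\end{equation}
Green's formula in $B_{r_k}(x_k)$ bounds $\fint_{B_\rho}|\n u|$ by $C\fint_{B_{r_k}}|\n u|$ plus the sum of $C\av{f+u}/\rho'$ over the dyadic radii $\rho'\in[\rho,r_k]$. The first term is $o(1)/r_k$, because $\n\hat u\to0$ in $L^1_{\rm loc}$. This proves \eqref{grad}.

\emph{Step 3. Finitely many splitting times.}
Write $x_k=(y_k,z_k)$. We may assume that $t_k'/L\to\sigma'$ and $t_k/L\to\sigma''$. If $\sigma'=\sigma''$, then \eqref{slope} follows from \eqref{grad} and \eqref{flux}. So let $\sigma'<\sigma''$.

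Since $\Psi\le C_\ka/\ga^2$, \eqref{mono} gives $\int_{s_k}^{t_k}R\,ds\le C_\ka$. We may assume that the measures $R\,ds$, written in the variable $\sigma$, converge to a finite measure $\mathfrak r$.

Lemma \ref{planes} applies at $x_k$ for any sequence of times in $[s_k,t_k]$. Suppose that for some times $(\sigma+o(1))L$ it produces a plane $P_j$ at distance $b>0$ from the origin. The form of the limit tensor then gives
\[
\liminf\int_{b/2<|x|<2b}|x|^{-n}|x\cdot\n\hat u|^2dx\ge c\,\Theta_j ,
\]
with $c$ independent of $b$. So $\mathfrak r$ has an atom of mass at least $c_\ka>0$ at $\sigma$, and this happens for only finitely many $\sigma$. Let $I\subset(\sigma',\sigma'')$ be a compact interval avoiding these values. At times in $LI$, a blow-up at $x_k$ has no plane other than $P$.

\emph{Step 4. The drop of the density on $I$.}
By \eqref{g2} we may assume that, for almost every $\sigma\in I$,
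\[
\omega(z_k,\rho)\to0,\qquad\ga^2\mathcal N(z_k,\sigma L)\to0,\qquad\text{where }\rho=e^{-\sigma L}.
\]
The first limit, together with the $C^1$ convergence away from $P$ in Lemma \ref{planes}, gives
\begin{equation}\label{slice}
2\pi E(x_k,\sigma L)=\int_{|y-y_k|<\rho}|\n u|^2(y,z_k)\,dy+o(1).
\end{equation}

Now put $w_k(x)=\ga(u(x_k+\rho x)-U(x_k,\sigma L))$, and note that $\ga\rho/r_k\to0$. By \eqref{grad}, $w_k$ is bounded in $W^{1,1}_{\rm loc}(\R^n)$. By Proposition \ref{eps}, its Laplacian tends to zero locally uniformly away from $P$, and it is precompact in $C^1_{\rm loc}(\R^n\setminus P)$. These bounds are uniform in $\sigma\in I$.

Let $w$ be a limit. Then $-\Delta w$ is a nonnegative measure on $P$, and $\fint_{B_t}|\n w|\le C_\ka/t$ for $t\ge1$. Since $\ga^2\mathcal N\to0$, the function $w$ does not depend on $z$. Hence $w=-b\log|y|+\text{const}$ for some $b\ge0$, and $\ga\theta(x_k,\sigma L)\to b$. It follows that, for almost every $\sigma\in I$,
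\[
\ga^2\rho\int_{|y-y_k|=\rho}|\n u|^2(y,z_k)\,d\cH^1-2\pi\ga^2\theta(x_k,\sigma L)^2\to0 .
\]
We integrate in $\sigma$, using bounded convergence and \eqref{slice}. For almost all $\sigma_1<\sigma_2$ in $I$ we get
\begin{equation}\label{drop}
E(x_k,\sigma_1L)-E(x_k,\sigma_2L)=2\int_{\sigma_1}^{\sigma_2}\vartheta^2d\sigma+o(1).
\end{equation}

\emph{Step 5. Comparison with the monotonicity formula.}
Put $\mathcal A=\ga^2R/4$ and $V'=dV/d\sigma$. All integrals in this step are over $[\sigma_1,\sigma_2]$. By \eqref{mono}, the left-hand side of \eqref{drop} equals $\int(4\mathcal A-2\psi)+o(1)$. Therefore
\[
\int(2\mathcal A-\vartheta^2)=\int\psi+o(1).
\]
Now $V'^2\le\mathcal A$, and $V'-\vartheta\to0$ in $L^1$ by \eqref{flux}. Hence $\int\mathcal A\le\int\psi+o(1)$. Expanding the square in $\cR$ and using \eqref{psi}, we obtain
\[
\int\cR=\int\big(\mathcal A-2V'+1+\vartheta-\psi\big)+o(1)\le\int(1-V')+o(1).
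\]
Finitely many such intervals cover $[\sigma',\sigma'']$ up to a set of arbitrarily small measure. On that set $\vartheta$ and $\cR^*$ are bounded. This proves \eqref{slope}.
\end{proof}

Let $\cX$ be the set of $\ka$-carriers for $G'$ at which $u\le(1+\ka)\ga$. By \eqref{b2} and Lemma \ref{whit}, its mass is not negligible. For $x=(y,z)$ we write $x^*=(y,z^*)$, where $z^*$ is a nearest point of $G'$, chosen measurably.

\begin{corollary}\label{chord}
Let $\ka>0$ be small and $h\le\ka^2$. The following hold for large $k$.
\begin{enumerate}
\item[(a)] $T_\ka\ge(1-4\ka)L$ on $D\times G'$.
\item[(b)] We have $s_k\le C\ka L$. If $x\in\cX$ and $T=T_\ka(x)$, then $T\ge(1-8\ka)L$,
\[
\int_{s_k}^T\cR^*(x^*,s)\,ds\le C\ka L,\qquad\text{and}\qquad V(x^*,s)\ge s/L-C\ka\quad\text{on }[s_k,T].
\]
\item[(c)] Let $\sigma>0$ be small, $z_k\in G'$ and $s_k\le s\le\sigma L$. Then $U(\cdot,s)^2\le C(h+\sigma)s$ on $D\times\{z_k\}$, and the planes of the slab at $(z_k,s)$ have total density at least $\Theta-C\sigma$.
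\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{grad} and \eqref{flux}, for $x\in D\times G'$ and $s\le\min\{T_\ka(x),4L\}$,
\begin{equation}\label{crude}
U(x,s)\le\sqrt{(h+o(1))s}+C_\ka s/\ga .
\end{equation}

(a) Suppose that $T_\ka(x_k)/L\to\sigma_1\le1$. By \eqref{crude}, $\sigma_1>0$. By \eqref{slope},
\[
\sqrt{(1-\ka/2)\sigma_1}\le\ka\sqrt{\sigma_1}+\sigma_1 .
\]
So $\sigma_1\ge1-3\ka$.

(b) By \eqref{osc}, $|U(x^*,s)-U(x,s)|\le C$ for $s\le T$. Hence $T_{2\ka}(x^*)\le T\le T_{\ka/2}(x^*)$, and (a) gives the lower bound for $T$. Since $x$ is not idle, $T\le(1+C\ka)L$. Therefore $V(x^*,T)=1+O(\ka)$, whereas $V(x^*,s_k)\le\ka+o(1)$. All assertions now follow from \eqref{slope}, applied with $\ka/2$ on $[s_k,T]$ and on $[s,T]$.

(c) The first claim is \eqref{crude} with $\ka=1$. Put $\rho=e^{-s}$. For $y\in D$, let $s'$ be the first time in $\{s_k,s_k+1,\dots\}\cap[s_k,s-3]$ at which $E((y,z_k),s')\le\e_1$. If there is no such time, $y$ lies within $O(\rho)$ of a plane of the slab. Otherwise Proposition \ref{eps} and \eqref{grad} give
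\[
|\n u(y,z)|\le Ce^{s'}/\ga+o(1)/r_k\qquad\text{for }|z-z_k|\le\rho .
\]
The set of $y$ with a given value of $s'$ has area at most $Ce^{-2s'}$. So these points contribute at most $Cs/\ga^2+o(1)\le C\sigma$ to the mean of $[|\n u|^2]$ over $|z-z_k|\le\rho$. By \eqref{good} this mean is $\Theta+o(1)$, and the claim follows.
\end{proof}

\section{Quantization}

Let $\cD$ be the set of densities of sheets of height zero. By Lemma \ref{planes} and a diagonal argument, $\cD$ is closed and bounded away from zero.

\begin{proposition}\label{quant}
Every element of $\cD$ is an integer multiple of $4\pi$.
\end{proposition}

By induction on the integer part of $\Theta/\inf\cD$, it suffices to prove the following statement:
\begin{quote}
\emph{If $\Theta\in\cD$ is not a sum of two or more elements of $\cD$, then $\Theta-4\pi$ is a finite, possibly empty, sum of elements of $\cD$.}
\end{quote}
Fix such a $\Theta$. A diagonal argument gives $\eta_0>0$ such that
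\begin{equation}\label{irr}
\text{no two or more sheets of heights at most $\eta_0$ have total density in }[\Theta-\eta_0,\Theta].
\end{equation}

\subsection{Finding a bottom level}

\begin{lemma}\label{find}
For every small $\eta>0$ there is a sheet of height at most $C\eta$, with density in $[\Theta-C\sqrt\eta,\Theta]$, that has a bottom level.
\end{lemma}

\begin{proof}
Start from a sheet of density $\Theta$ and height zero. For a dyadic subcube $q$ of $Q$ of side $\ell(q)\le r_k$, put $s(q)=-\log\ell(q)$. Call $q$ \emph{near} if $\dist(q,G)\le\ell(q)$. Call it \emph{active} if $\theta(x,s(q))\ge\sqrt{\eta/s(q)}$ for some $x\in D\times q$.

We have $\theta(x,s+t)\le e^{mt}\theta(x,s)$ for $t\ge0$. So if $q$ is near and has no active proper ancestor, \eqref{flux} gives
\begin{equation}\label{low}
U(x,s)^2\le C\eta s\qquad\text{for }x\in D\times q,\quad s_k\le s\le s(q)+\log2 .
\end{equation}

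Let $x=(y,z)$ be a $1$-carrier for $G$. The cubes containing $z$ with $s(q)\le T_1(x)$ are near. By \eqref{low} one of them is active, since $U(x,T_1(x))^2=T_1(x)$. Thus all carriers lie over maximal active cubes that are near. By Lemmas \ref{planes} and \ref{whit}, the carriers have mass $(\Theta+o(1))|Q|$. So over one of these cubes, say $q$, they have mass at least $(\Theta-o(1))|q|$.

Put $s=s(q)$, and consider the slab at time $s$ through a point of $G$ within $\ell(q)$ of $q$. By \eqref{low} its planes have heights at most $C\eta$. By \eqref{F}, the carriers over $q$ are within $O(\ell(q))$ of these planes. The last assertion of Lemma \ref{planes} shows that their total density is at least $\Theta-C\sqrt\eta$. By \eqref{irr} there is exactly one plane.

Rescale by $\ell(q)$ around this plane. Let $\mathfrak e$ be a limit, on $\R^n\times[0,\infty)$, of the image of $\hat u\hat f\,dx$ under the map $x\mapsto(x,\hat u/\sqrt s)$. By \eqref{growth} it is carried by $P\times[\sqrt2,\infty)$. It is not zero, because $q$ is active and the levels $u\ge K\sqrt s$ contribute at most $C/K$ to $\sqrt s\,\theta$. By Lemma \ref{planes} we can write $\mathfrak e=dz\otimes\mathfrak e_z$.

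Recentre at a Lebesgue point $z$ of this family with $\mathfrak e_z\ne0$, and shrink. The limit measure becomes the product of $\cH^m\llcorner P$ and $\mathfrak e_z$. Then $\ga=\sqrt s\,\min\operatorname{spt}\mathfrak e_z$ is a bottom level. Here \eqref{growth} is used to control $F$ and the levels $u^2\le s$.
\end{proof}

\subsection{Reduction to a standard sheet}

We call a sheet \emph{standard} if it has height zero and a bottom level $\ga$, and if, locally in $\R^n$ and for every $\e>0$,
\begin{equation}\label{std}
\ga\n_z\hat u\to0\text{ in }L^2,\qquad\ga\hat f\,dx\wk4\pi\cH^m\llcorner P,\qquad\ga\hat f\1_{\{|\hat u-\ga|>\e\ga\}}\to0\text{ in }L^1 .
\end{equation}

\begin{lemma}
There is a standard sheet of density $\Theta$.
\end{lemma}

\begin{proof}
We begin with an observation. Let $\ka$ be small, and take a sheet with a bottom level, height at most $\ka^2$ and density in $[\Theta-C\ka,\Theta]$. Let $x\in\cX$ and $s\in[\sqrt\ka L-2,2\sqrt\ka L]$. By Corollary \ref{chord}(c) and \eqref{irr}, the slab at $(z^*,s)$ has a single plane. Its density is at least $\Theta-C\sqrt\ka$ and its height is at most $C\sqrt\ka$. We have $|x-x^*|=o(e^{-s})$, so by \eqref{F} the plane passes through the origin of the blow-up at $x^*$. Thus the centre $x^*$ and the time $s$ define a sheet. By \eqref{g1}, it satisfies \eqref{b1} with the same $\ga$. Letting $\ka\to0$ along a diagonal sequence gives a sheet of density $\Theta$ and height zero that satisfies \eqref{b1} and $\sqrt s\le\ga\le s$.

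\emph{Step 1. A uniform version of \eqref{b2}.}
Apply the observation to the sheets of Lemma \ref{find}. By Corollary \ref{chord}(b) we can choose $s$ with $\cR(x^*,s)\le C\sqrt\ka$. In the diagonal sequence, therefore, $\vartheta\to1$ and $\vartheta-\psi\to0$ at the centre. By \eqref{psi} and \eqref{b1}, the measure $\ga\hat f\,dx$ on the unit ball has total mass $2|\mathbb S^{n-1}|+o(1)$, and it concentrates where $u/\ga\to1$. We have obtained a sheet of density $\Theta$ and height zero, with bottom level $\ga$, for which the lower limit in \eqref{b2} is at least $2|\mathbb S^{n-1}|$ for every $\e$.

\emph{Step 2. Choice of $m+1$ centres.}
We now work with this sheet. The mass of $\cX$ is at least $cr_k^m$, with $c$ independent of $\ka$. By Corollary \ref{chord}(b) and Fubini's theorem, there is $s\in[\sqrt\ka L,2\sqrt\ka L]$ such that
\[
\cX'=\{x\in\cX:\cR^*(x^*,s)\le C\sqrt\ka\}
\]
carries half of the mass of $\cX$. Put $\rho=e^{-s}$.

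By \eqref{F}, $E(\cdot,s)>\e_1$ on $\cX$. So $\cX$ is covered by $C(r_k/\rho)^m$ balls of diameter $\rho/4$. In one of them $\cX'$ has mass at least $c\rho^m$. By Lemma \ref{idle}(ii), for each fixed $t\le1$ a ball of radius $t\rho$ centred in $\cX$ has mass at most $C(t\rho)^m$. Hence this part of $\cX'$ does not lie in the $c'\rho$-neighbourhood of any affine $(m-1)$-plane. It therefore contains points $x_0,\dots,x_m$ spanning a simplex of $m$-dimensional volume at least $c''\rho^m$. The constants $c',c''$ do not depend on $\ka$.

\emph{Step 3. Conclusion.}
Apply the observation at $(x_0^*,s)$. In the diagonal sequence, let $\xi_i$ be the rescaled points $x_i^*$, so that $\xi_0=0$ and $|\xi_i|\le\frac12$. By \eqref{F} their limits lie on $P$, and they span $P$. After rotating the coordinates by $o(1)$, we may assume that $\xi_i\in P$.

Let $B$ be a unit ball centred at a point of $P$ at distance $3$ from the origin. It is contained in all the annuli $1<|x-\xi_i|<e^2$. Since $\cR^*(x_i^*,s)\to0$,
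\[
\ga(x-\xi_i)\cdot\n\hat u\to-2\quad\text{in }L^2(B),\qquad i=0,\dots,m .
\]
Taking differences, we find $\ga\n_z\hat u\to0$, and then $\ga\,y\cdot\n_y\hat u\to-2$, in $L^2(B)$. Testing the equation with functions $\chi(|y|)\zeta(z)$, where $\chi=1$ near $0$, gives the second limit in \eqref{std} on $B$. The third follows from \eqref{b1} and \eqref{psi}, because $\vartheta-\psi\to0$ on some ball around $\xi_0$ that contains $B$. Recentre at the centre of $B$ and shrink.
\end{proof}

\subsection{Almost every slice reaches the bottom level}

Fix a standard sheet of density $\Theta$ and a small $\ka>0$. Put $s_1=(1-9\ka)L$ and $\rho_1=e^{-s_1}$.

\begin{lemma}\label{LP}
For most $z$ there is $y\in D$ such that $U((y,z),s_1)\ge(1-C\ka)\ga$.
\end{lemma}

\begin{proof}
On a large fixed multiple of $D\times Q$, let $\nu=\ga f\sqrt{\det g}$, and let $\nu'$ be its restriction to the points that are not $\ka$-idle. By \eqref{F}, $\nu'$ is supported in $|y|\le r_k/2$. By Lemma \ref{idle}(i),
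\begin{equation}\label{rem}
\|\nu-\nu'\|_{L^1}\le C_\ka\ga e^{-cs_k}r_k^m .
\end{equation}
Let $\phi$ and $\phi'$ be radial mollifiers supported in the unit balls of $\R^m$ and $\R^2$. A subscript $\rho$ denotes the $L^1$-preserving dilation. Put
\[
\Phi_\rho=\phi'_\rho\otimes\phi_\rho,\qquad\Pi(z)=\int\nu'\,dy,\qquad\Pi^\rho=\Pi*\phi_\rho*\phi_\rho .
\]
By \eqref{std}, $\Pi^{r_k}\to4\pi$ uniformly on $Q$. With $\tilde\phi(z)=z\phi(z)$, differentiation in $\rho$ gives
\begin{equation}\label{repr}
\Pi^{\rho_1}-\Pi^{r_k}=2\int_{\rho_1}^{r_k}\tilde\phi_\rho*b^\rho\,\frac{d\rho}\rho,\qquad b^\rho(\zeta)=\int\rho\n_z(\nu'*\Phi_\rho)(y,\zeta)\,dy ,
\end{equation}
where the convolution includes the scalar product. To evaluate this on $G'$ we need $b^\rho(\zeta)$ only for $\dist(\zeta,G')\le\rho$, and we replace it by zero elsewhere.

For such $\zeta$, Corollary \ref{chord}(a) with $2\ka$ and \eqref{osc} show that $T_\ka\ge-\log\rho$ on $D\times\{|z-\zeta|\le\rho\}$. By \eqref{F}, the integrand of $b^\rho(\zeta)$ is therefore supported in a set $Y$ of area at most $C_\ka\rho^2$. On $Y$ we write $\nu'=\nu+(\nu'-\nu)$, and split $b^\rho=b^\rho_1+b^\rho_2$ accordingly. Then
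\[
|b_1^\rho(\zeta)|^2\le C_\ka\rho^4\big[|\n_z\nu*\Phi_\rho|^2\big](\zeta),\qquad\|b_2^\rho\|_{L^1}\le C\|\nu-\nu'\|_{L^1}.
\]
There are at most $L$ units of time in \eqref{repr}. So by \eqref{rem}, the contribution of $b_2^\rho$ is $o(r_k^m)$ in $L^1$.

By the equation, $\n_z\nu$ is a sum of second derivatives of functions bounded by $C\ga(|\n_zu|+r_k^2|\n u|)$ and first derivatives of functions bounded by $C\ga u$. Plancherel's theorem and \eqref{std} give
\[
\int_{\rho_1}^{r_k}\|b_1^\rho\|_{L^2}^2\frac{d\rho}\rho\le C_\ka\ga^2\int_{|x|<Cr_k}\big(|\n_zu|^2+r_k^4|\n u|^2+r_k^2u^2\big)\,dx=o(r_k^m).
\]
Since $\int\tilde\phi=0$, Plancherel's theorem and the Cauchy--Schwarz inequality also give
\[
\Big\|\int\tilde\phi_\rho*b_1^\rho\,\frac{d\rho}\rho\Big\|_{L^2}^2\le C\int\|b_1^\rho\|_{L^2}^2\frac{d\rho}\rho .
\]
Hence $\Pi^{\rho_1}(z)=4\pi+o(1)$ for most $z$.

By \eqref{std} and Lemma \ref{whit}, the points of $D\times Q$ outside $\cX$ contribute $o(r_k^m)$ to $\|\Pi\|_{L^1}$. So for most $z$ there is a point $(y,z')\in\cX$ with $|z-z'|\le2\rho_1$. The lemma follows from Corollary \ref{chord}(b) and \eqref{osc}.
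\end{proof}

\subsection{Proof of Proposition \ref{quant}}

By \eqref{std}, there are $\delta_k\to0$ and a closed set $G''\subset G'$, containing most $z$, on which the conclusion of Lemma \ref{LP} holds and
\[
\mathcal M[\ga f\1_{\{u>2\ga\}}]\le\delta_k^2 .
\]
Choose $s_2=L/\delta_k+O(1)$ so that $\rho_2=e^{-s_2}$ is a dyadic fraction of $r_k$. We have $-\Delta(u-2\ga)_+\le f\1_{\{u>2\ga\}}$, and $U(\cdot,s_k)=o(\ga)$. So \eqref{sub} and \eqref{osc} give
\begin{equation}\label{3g}
U(x,s)\le3\ga\qquad\text{if }y\in D,\quad s_k\le s\le s_2,\quad\dist(z,G'')=O(e^{-s}).
\end{equation}
Since $\ga^2=o(s_2)$, the planes of any slab at $(z_k,s_2)$ with $z_k\in G''$ have height zero. Their densities $\Theta_j$ therefore belong to $\cD$.

\emph{Step 1. For a suitable $z_k\in G''$ we have $\sum\Theta_j\ge\Theta-4\pi$.}
By Lemma \ref{planes} and \eqref{std}, the set $\{u>4\ga\}$ has mass $(\Theta-4\pi+o(1))|Q|$ in $D\times Q$. By \eqref{3g} and Lemma \ref{whit}, its part with $\dist(z,G'')>\rho_2$ has negligible mass. So there is a dyadic cube $q$ of side $\rho_2$, within $\rho_2$ of some $z_k\in G''$, over which this set has mass at least $(\Theta-4\pi-o(1))|q|$. By \eqref{3g} and Proposition \ref{eps}, its points over $q$ satisfy $E(\cdot,s_2)>\e_1$. They are thus within $O(\rho_2)$ of the planes of the slab, and Lemma \ref{planes} gives the claim.

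\emph{Step 2. For this $z_k$ we have $\sum\Theta_j\le\Theta-4\pi+C\ka$.}
Let $y_k$ be given by Lemma \ref{LP}, and let $\bar u(y)$ be the mean of $u(y,\cdot)$ over $|z-z_k|<\rho_2$. By \eqref{good}, the mean of $u$ over $\{|y-y_k|<\rho,\ |z-z_k|<t\}$ changes by at most $Ct/\rho$ when $t\le\rho$ is halved. Also $\bar u$ has bounded Dirichlet integral. So for $\rho_2\le\rho\le r_k$, the mean of $\bar u$ on the circle $|y-y_k|=\rho$ differs from $U((y_k,z_k),-\log\rho)$ by $O(1)$. Comparing $\rho=\rho_1$ with $\rho=r_k$, we get
\[
\int_{\rho_1<|y-y_k|<r_k}\frac{|\n\bar u|}{2\pi|y-y_k|}\,dy\ge(1-C\ka)\ga .
\]
Let $Y$ be the union of the discs of radius $\rho_2$ around the planes of the slab. It contributes only $O(\rho_2/\rho_1)=o(1)$ to this integral. By the Cauchy--Schwarz inequality,
\[
\int_{\{|y|<2r_k\}\setminus Y}|\n\bar u|^2dy\ge\frac{2\pi(1-C\ka)^2\ga^2}{s_1-s_k}\ge4\pi-C\ka .
\]
The mean of $[|\n u|^2]$ over $|z-z_k|<\rho_2$ is $\Theta+o(1)$, and $Y$ contributes $\sum\Theta_j+o(1)$ to it. The claim follows from Jensen's inequality.

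The number of planes is bounded independently of $\ka$, and $\cD$ is closed. Letting $\ka\to0$, we conclude that $\Theta-4\pi$ is a finite sum of elements of $\cD$. This proves Proposition \ref{quant}.\qed

\section{Completion of the proof of Theorem \ref{main}}

We return to the original sequence. Assertion (i) is contained in Lemma \ref{weak} and Proposition \ref{rect}.

At $\cH^m$-almost every $p\in S$, the rescalings of $\mu$ converge to $\Theta(p)\cH^m\llcorner T_pS$, the point $p$ is a Lebesgue point of $A$, the tensor $A(p)$ vanishes on $T_pS$, and \eqref{typ} holds. Take normal coordinates at $p$ with $P=T_pS$, and let $r_k\to0$ slowly enough. This defines a sheet of density $\Theta(p)$ and height zero. By Proposition \ref{quant}, $\Theta(p)=4\pi N(p)$ with $N(p)$ a positive integer. Together with Lemma \ref{weak}, this proves (ii).

The tensor $\frac12\mathrm{Id}-A$ is one half of the projection onto $T_pS$. Passing to the limit in \eqref{stress}, we therefore obtain, for every smooth vector field $X$,
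\begin{equation}\label{balance}
\begin{split}
2\pi\int_SN\dv_SX\,d\cH^m=-\int_M\Big(&\big(\tfrac12|\n u_\infty|^2-F_\infty\big)\dv X-\n X(\n u_\infty,\n u_\infty)\\
&-\tau_\infty u_\infty X\cdot\n u_\infty-X\cdot\n_xF_\infty\Big)dv .
\end{split}
\end{equation}
If $u_\infty$ is bounded, it belongs to $W^{2,q}$ for all $q<\infty$, and so it satisfies \eqref{stress} itself. The right-hand side of \eqref{balance} then vanishes. This proves (iii).\qed

\begin{proof}[Proof of Corollary \ref{model}]
Here $f_\infty=0$, so $u_\infty=0$ and the varifold is stationary. If it were zero, the set $S$ of Proposition \ref{rect} would be empty, and $u_k\to0$ uniformly. But at a maximum point of $u_k$ the equation gives $\tau_k\le\lambda_ke^{u_k^2}$, and the right-hand side would tend to zero. So the varifold is not zero. When $n=3$, it is a geodesic net, because every stationary integral $1$-varifold is one \cite{AA}.
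\end{proof}

\end{document}
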